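\documentclass[letterpaper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator*{\E}{\mathbf{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\Fq}{\mathbb{F}_q}
\newcommand{\ZQ}{\mathbb{Z}_Q}
\newcommand{\bits}{\{0,1\}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Stab}{\mathrm{Stab}}
\newcommand{\Bin}{\mathrm{Bin}}
\newcommand{\All}{\Pi_{\mathrm{all}}}
\newcommand{\kClique}{$k$-\textsc{Clique}}

\title{Tight Average-Case Complexity of Counting All Cliques in $G(n,1/2)$\\ Under Worst-Case Assumptions}
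\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The cliques of the random graph $G(n,1/2)$ can be counted in time $n^{O(\log n)}$ by listing them.
We show, from worst-case assumptions, that this is optimal up to the constant in the exponent, even for algorithms that only guess the parity of the count slightly better than a coin toss.
The same holds for counting the cliques of size $c\log_2 n$, for every fixed $0<c<2$.
This includes Karp's range $1<c<2$, where no efficient way to find a single such clique is known.
\begin{description}
\item[Tight Average-Case Complexity.]
Fix $\epsilon>0$.
No polynomial-time algorithm computes the parity of any of these counts with probability $1/2+\epsilon$, or its exact value with probability $\epsilon$, unless $\mathsf{W}[1]$ has randomized fixed-parameter algorithms.
If detecting a clique of size $\log_2 N$ in an $N$-vertex graph needs time $N^{\Omega(\log N)}$ in the worst case, then these tasks need time $n^{\Omega(\log n)}$.
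\item[Worst-to-Average Reduction.]
A $T(n)$-time algorithm for any of these tasks solves $k$-\textsc{Clique} on all $N$-vertex graphs in time $2^{O(k^2)}n^{O(1)}T(n)$, where $n=(N2^k)^{O(1)}$.
\item[Hardness Self-Amplification.]
With polynomial overhead and on polynomially smaller graphs, success probability $1/2+\epsilon$ can be raised to $1-2^{-\Omega(\log^2 n)}$.
\end{description}
Earlier reductions to counting $k$-cliques in $G(n,1/2)$ cost as much as listing once $k$ reaches $\log_2 n$.
We avoid this cost by leaving most of the graph random and using it to suppress the unwanted cliques.
The amplification rests on a sampler lemma with quasi-polynomially small error for random induced subgraphs.
\end{abstract}

\tableofcontents

\section{Introduction}

Average-case complexity asks whether a problem remains hard on typical inputs.
The most convincing evidence is a reduction from a worst-case problem, and such a reduction says the most when neither the problem nor the distribution was designed for it.

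The cliques of the Erd\H{o}s--R\'enyi graph $G(n,1/2)$ are a classical test case.
The largest one has $(2+o(1))\log n$ vertices, where $\log=\log_2$, and all of them can be listed in time $n^{(1/2+o(1))\log n}$.
A greedy algorithm reaches size about $\log n$.
Karp~\cite{Kar76} asked whether size $(1+\epsilon)\log n$ can be reached in polynomial time, and this is still open (see~\cite{LPPV26}).

For counting problems, worst-case-to-average-case reductions are available when the pattern is small~\cite{GR18,BBB19,Gol20,DLW20,HS21}.
Hirahara and Shimizu~\cite{HS21} set the goal of a \emph{sharp threshold}: a natural problem and a natural distribution for which one running time suffices, while any substantially smaller one fails on most inputs.
They obtained such a threshold for counting fixed bicliques in a tuple of independent random bipartite graphs, under the Strong Exponential Time Hypothesis.
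A refutation of that hypothesis, and of the Exponential Time Hypothesis (ETH) itself, has since been announced~\cite{Ope26}; see~\cite{Mol26} for an account.

These reductions do not reach the cliques that make up the bulk of $G(n,1/2)$.
They treat the number of $k$-cliques as a polynomial of degree $\binom k2$ in the edges.
Decoding this polynomial takes $2^{\binom k2}$ or more queries, and the error of the average-case solver must be below the reciprocal of that number.
For $k=\log n$, the reduction is therefore as slow as listing.

In this paper we establish a sharp threshold, up to the constant in the exponent, for the following problems on a single sample of $G(n,1/2)$.

\begin{definition}[Clique Counting Problems]\label{def:problems}
For an $n$-vertex graph $G$, let $\All(G)$ be the number of cliques of $G$, of all sizes.
For a rational constant $c\in(0,2)$, let $\Pi_c(G)$ be the number of cliques with exactly $\lceil c\log n\rceil$ vertices.
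An algorithm $A$ computes $\Pi$ \emph{modulo $Q$ with advantage $\epsilon$} at size $n$ if
\[
\Pr[A(G)\equiv\Pi(G)\pmod Q]\ge 1/Q+\epsilon,
\]
where the probability is over $G\sim G(n,1/2)$ and the coins of $A$.
\end{definition}

We use two worst-case assumptions.
The first is the basic assumption of parameterized complexity, in its randomized form: \kClique{} has no randomized $f(k)N^{O(1)}$-time algorithm on $N$-vertex graphs~\cite{DF13}.
The second concerns a problem studied in~\cite{PY96,FK97}.

\begin{hypothesis}[Log-Clique Hypothesis]\label{hyp}
There is a constant $\gamma_0>0$ such that no randomized $O(N^{\gamma_0\log N})$-time algorithm decides whether an arbitrary $N$-vertex graph has a clique of size $\lceil\log N\rceil$.
\end{hypothesis}

Hypothesis~\ref{hyp} follows from a randomized form of the $k\times k$ Clique Hypothesis, which Szeider~\cite{Sze26} proposed as a successor to ETH (Remark~\ref{rem:kxk}).
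The announced algorithms for satisfiability are not known to refute either assumption; see~\cite{Mol26}.

\begin{theorem}[Average-Case Complexity of Counting Cliques]\label{thm:main}
Let $\Pi$ be $\All$ or $\Pi_c$, and let $Q\ge2$ and $\epsilon>0$ be constants.
\begin{enumerate}
\item $\Pi$ can be computed in time $n^{(1/2+o(1))\log n}$ on a $1-o(1)$ fraction of the $n$-vertex graphs.
\item Unless \kClique{} has a randomized $2^{O(k^2)}N^{O(1)}$-time algorithm, no randomized polynomial-time algorithm computes $\Pi$ modulo $Q$ with advantage $\epsilon$ for all large $n$.
\item Under Hypothesis~\ref{hyp}, there is a constant $\gamma>0$, independent of $\epsilon$, such that no randomized $n^{\gamma\log n}$-time algorithm does so.
\end{enumerate}
Items 2 and 3 also hold for algorithms that output the exact value of $\Pi$ with probability at least $\epsilon$.
\end{theorem}

We know of no earlier superpolynomial average-case lower bound from a worst-case assumption for $\All$, or for $\Pi_c$ with $c\ge1$.
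By complementation, Theorem~\ref{thm:main} applies to counting the independent sets of $G(n,1/2)$.
It also applies to the parity of the Euler characteristic of the random clique complex, which equals the parity of the number of nonempty cliques.

The lower bounds come from one unconditional reduction.

\begin{theorem}[Worst-Case-to-Average-Case Reduction]\label{thm:reduction}
Let $\Pi$, $Q$ and $\epsilon$ be as in Theorem~\ref{thm:main}.
There are constants $\delta,C>0$, depending only on $\Pi$ and the largest prime factor of $Q$, such that the following holds for all large $n$.
Given a $T(n)$-time algorithm that computes $\Pi$ modulo $Q$ with advantage $\epsilon$ at size $n$, we can solve every $N$-vertex instance of \kClique{} with $N2^k\le n^\delta$ in randomized time
\[
2^{Ck^2}\,n^{C}\,T(n),
\]
with one-sided error at most $1/3$.
\end{theorem}

The reduction makes quasi-polynomially many queries when $k=\Theta(\log n)$, and it needs all of them to be answered correctly.
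What makes this possible is the following amplification theorem, stated here for the parity of $\All$.

\begin{theorem}[Hardness Self-Amplification]\label{thm:amp-intro}
For all constants $\epsilon,\lambda>0$ there is a randomized polynomial-time procedure with the following property.
Let $A$ compute $\All$ modulo $2$ with advantage $\epsilon$ at size $n$.
With probability $n^{-O(1)}$, the procedure outputs a size $m\ge n^{1-\lambda}$ and a randomized polynomial-time oracle algorithm $B$ such that $B^A$ computes $\All$ modulo $2$ on all but a $2^{-\Omega(\log^2 n)}$ fraction of the $m$-vertex graphs.
\end{theorem}

For $c<1$, the amplification also gives an equivalence between the average case and the worst case of the same problem, with no assumption.

\begin{theorem}[Equivalence Below Size $\log n$]\label{thm:equiv}
Fix a rational $c\in(0,1)$, a prime $q$, and $\epsilon\in(0,1-1/q)$.
The following are equivalent.
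\begin{enumerate}
\item For every $\gamma>0$ and all large $n$, some circuit of size $n^{\gamma\log n}$ computes $\Pi_c$ modulo $q$ with advantage $\epsilon$.
\item For every $\gamma>0$ and all large $n$, some circuit of size $n^{\gamma\log n}$ computes $\Pi_c$ modulo $q$ on every $n$-vertex graph.
\end{enumerate}
\end{theorem}

Our results concern counting, and they do not settle Karp's question about finding a clique.
We also treat only constant $\epsilon$, and the constant $\gamma$ that we obtain is far below $1/2$.

\section{Overview of Our Proof Techniques}

Section~\ref{sec:ov-scaffold} describes the reduction for a solver that almost never errs.
Section~\ref{sec:ov-amp} describes how to obtain such a solver.

\subsection{Planting an Instance on a Random Scaffold}\label{sec:ov-scaffold}

The total number of cliques of a typical $m$-vertex graph is given by a polynomial of degree $\Theta(\log^2m)$.
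We can afford to decode polynomials of degree $\delta\log^2 m$ for a small constant $\delta$, and no more.
So we cannot overwrite the whole random graph by a worst-case one.

We split the vertices into $P=2\log m-\Theta(k)$ parts and, by inclusion-exclusion, count only the cliques that meet every part.
A random graph has no clique much larger than $2\log m$, so each of these cliques has only $O(k)$ vertices beyond one per part.
We take control of two kinds of pairs: those inside a part, and those among the first $k$ parts.
Every counted clique contains only $O(k^2)$ such pairs.
Hence, with $2^{O(k^2)}$ uniformly random queries, we can make every part an independent set and write a \kClique{} instance on the first $k$ parts.

All other pairs stay random, and we call them the \emph{scaffold}.
The resulting count is a sum, over the $k$-cliques of the instance, of the number of their extensions through the scaffold.
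We cannot compute these multiplicities, and we may be unable to find even one extension.
But the sum is zero on a no-instance, and a second-moment estimate shows that it is nonzero with probability $m^{-O(1)}$ on a yes-instance.
This is enough to decide \kClique.

\subsection{Hardness Self-Amplification}\label{sec:ov-amp}

Add a few constant-size groups of vertices to a graph $R$, with no edges between different groups.
No clique meets two groups, so the clique count is a sum with one term per group.
By switching edges inside a group on and off, we can isolate the clique count of its common neighborhood in $R$.
A constant-size pattern cannot be detected in $G(n,1/2)$, so the solver still works on these graphs.
We use this gadget in the first two of three steps.

\paragraph*{From a small advantage to a small constant error.}
We list-decode the solver's answers over all settings of the switches, and then apply a direct product theorem twice.

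\paragraph*{From constant error to inverse-polynomial error.}
One round divides the number of vertices by about $4$, makes $O(1)$ queries, and divides the error by any prescribed constant $M$.
The ability to take $M$ arbitrarily large comes from hypercontractivity.
It lets us reach error $n^{-C}$ while losing only $\lambda\log n$ in the clique size, which is essential when $c$ is close to $2$.

\paragraph*{From inverse-polynomial error to quasi-polynomial error.}
As a function of the neighborhood of one vertex, the clique count has degree only $O(\log n)$.
So error $n^{-C}$ suffices to count, for most graphs $H$, the cliques of \emph{every} induced subgraph of $H$.
We then embed the input at a random position in a graph that is $g$ times larger.
Our sampler lemma says that all but a $2^{-\Omega(\log^2 g)}$ fraction of the inputs are likely to land in a good $H$.

\subsection{Related Work}

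\paragraph*{Average-Case Complexity of Subgraph Counting.}
Decoding a low-degree polynomial is the classical route to average-case hardness~\cite{Lip91}.
Goldreich and Rothblum~\cite{GR18} applied it to clique counting under a specially constructed distribution.
Boix-Adser\`a, Brennan and Bresler~\cite{BBB19} handled Erd\H{o}s--R\'enyi graphs, and Goldreich~\cite{Gol20} simplified and improved the parity case.
For $k$-cliques in $G(n,1/2)$, the overhead and the inverse error tolerance of these two reductions are $2^{\Omega(k^2)}$.
Other fixed patterns are treated in~\cite{DLW20,HS21}.
Our use of parts and inclusion-exclusion follows~\cite{BBB19,HS21}, and our local decoder is that of Bafna, Srinivasan and Sudan~\cite{BSS17}.
Strelchuk, Subramanian and Weso{\l}owski~\cite{SSW26} prove average-case hardness of Betti number estimation from planted clique, which is an average-case assumption.

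\paragraph*{Hardness Amplification.}
Raising the error tolerance of these reductions was posed as an open problem in~\cite{BBB19,Gol20}; see also~\cite{NM24}.
Hirahara and Shimizu~\cite{HS21} reached success probability $1/2+n^{-\epsilon}$ for fixed-size cliques on a disjoint union of random graphs.
They later introduced hardness self-amplification~\cite{HS22,HS23} and reached $1/2+\epsilon$ for the parity of triangles on a single random graph.
Couteau, Melissaris and Sajith~\cite{CMS26} recently gave a uniform reduction for that problem.
We take two ideas from this line of work: finding a sum of independent terms inside one instance~\cite{HS22}, and analyzing a random embedding into a larger instance as a sampler~\cite{HS23,HS24}.
Our direct product theorem is a constant-parameter version of those in~\cite{IJK09,IJKW10}, and we include a proof.
The $\log^2$ in our sampler lemma parallels the threshold bounds of Bourgain and Kalai~\cite{BK97} for graph properties, which also combine hypercontractivity with the vertex structure of Fourier coefficients.

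\subsection{Organization}

Section~\ref{sec:prelim} fixes notation and states the full amplification theorem, Theorem~\ref{thm:amp}, which contains Theorem~\ref{thm:amp-intro}.
Section~\ref{sec:reduction} derives Theorems~\ref{thm:reduction}, \ref{thm:main} and~\ref{thm:equiv} from it.
Sections~\ref{sec:sampler} and~\ref{sec:dp} prove the sampler lemma and the direct product theorem.
Section~\ref{sec:amp} proves Theorem~\ref{thm:amp}.

\section{Formal Definitions}\label{sec:prelim}

\paragraph*{Notation and Computational Model.}
Let $\cG_n$ be the uniform distribution on graphs with vertex set $[n]$, and let $\cG_n(\cB)$ be the measure of a set $\cB$ of graphs.
The induced subgraph $G[U]$ is viewed as a graph on $[|U|]$ by listing $U$ in increasing order.
The empty set and the singletons are cliques, and $\omega(G)$ is the clique number.
A \emph{$\rho$-random subset} contains each element independently with probability $\rho$.
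Algorithms may draw uniform elements from finite sets; simulating these draws with coins adds negligible error.

\paragraph*{Weighted Clique Counts.}
For a sequence of integers $a=(a_0,a_1,\ldots)$ and an integer $s\ge0$, define
\[
Z_s(G)=\sum_{T\text{ clique of }G}a_{|T|+s}.
\]
If $a$ is the all-ones sequence, then $Z_s=\All$ for every $s$.
If $a$ is the indicator of $K=\lceil c\log n\rceil$, then $Z_0=\Pi_c$ on $n$-vertex graphs, and $Z_s$ counts the cliques of size $K-s$.
The sequence $a$ is fixed once the input size $n$ of the original solver is fixed.
It does not change when we pass to smaller graphs.

\paragraph*{Polynomials on the Boolean Cube.}
The next lemma is the decoder of~\cite{BSS17}. We repeat the short proof.

\begin{lemma}[Local Decoding]\label{lem:decode}
Let $q$ be a prime and $d\ge1$.
Given $x\in\bits^N$, we can sample a list of at most $4^{qd}$ points $z\in\bits^N$, in time $4^{qd}\mathrm{poly}(N,q,d)$, such that each point is uniformly distributed and
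$\Psi(x)=\sum_z\Psi(z)$
for every polynomial $\Psi$ over $\Fq$ of degree at most $d$.
\end{lemma}
\begin{proof}
Let $\kappa\le qd$ be the least power of $q$ exceeding $d$, and choose $h:[N]\to[2\kappa]$ uniformly.
For $y\in\bits^{2\kappa}$ put $z(y)_i=x_i\oplus y_{h(i)}$.
The list consists of the points $z(y)$ for which $y$ has exactly $\kappa$ ones and $y_{2\kappa}=0$.
Each of them is uniform.

The function $y\mapsto\Psi(z(y))$ is a multilinear polynomial of degree at most $d$ with constant term $\Psi(x)$.
Monomials containing $y_{2\kappa}$ vanish on the list.
Any other monomial of degree $i$ sums to $\binom{2\kappa-1-i}{\kappa-1}$.
By Lucas' theorem, this is $1$ modulo $q$ for $i=0$ and is $0$ for $1\le i<\kappa$.
\end{proof}

\begin{fact}\label{fact:nonzero}
A nonzero multilinear polynomial of degree $d$ over a field is nonzero on at least a $2^{-d}$ fraction of $\bits^N$.
\end{fact}

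Indeed, such a polynomial stays nonzero under every assignment to the variables outside one monomial of degree $d$.

\paragraph*{The Amplification Theorem.}
An oracle below is a deterministic function, and an oracle call takes unit time.

\begin{theorem}[Refinement of Theorem~\ref{thm:amp-intro}]\label{thm:amp}
Fix $\lambda\in(0,1/4]$, $Q\ge2$ and $\epsilon>0$.
There are a constant $C_1$, depending only on $\lambda$ and the largest prime factor of $Q$, and a randomized procedure such that the following holds for all large $n$.
Let $s$ be an odd integer with $\lambda\log n\le s\le(1-3\lambda)\log n$, and put
\[
m=\lfloor n^{1-2\lambda}2^{-s}\rfloor,\qquad b=\Bigl(\frac{\lambda\log n}{4}\Bigr)^2 .
\]
Let $a$ be any integer sequence, and let the oracle $A$ compute $Z_0$ modulo $Q$ with advantage $\epsilon$ at size $n$.

Given $n$, $s$ and $a_s\bmod Q$, the procedure runs in time $n^{C_1}$ and outputs a prime $q\mid Q$ and a randomized $n^{C_1}$-time oracle algorithm $B$.
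With probability at least $n^{-C_1}$ this output is \emph{good}: there is a set $\cE$ of graphs with $\cG_m(\cE)\le2^{-b}$ such that, for every $m$-vertex graph $G\notin\cE$ and every $U\subseteq[m]$,
\[
\Pr_B\bigl[B^A(G,U)\equiv Z_s(G[U])\pmod q\bigr]\ge1-2^{-n}.
\]
\end{theorem}

A randomized solver with advantage $\epsilon$ yields such an oracle: if we fix its coins at random, then with probability at least $\epsilon/2$ the resulting function has advantage $\epsilon/2$.
Theorem~\ref{thm:amp-intro} is the case where $a$ is all ones, $Q=2$, $U=[m]$, the parameter $\lambda$ is small, and $s$ is as small as allowed.

\section{Average-Case Complexity of Counting Cliques}\label{sec:reduction}

In this section we assume Theorem~\ref{thm:amp}.
Sections~\ref{sec:r1} to~\ref{sec:r3} prove Theorem~\ref{thm:reduction}.

\paragraph*{Parameters.}
Write $L=\log n$.
Let $\lambda=\min\{c,2-c\}/20$ for $\Pi_c$, and let $\lambda=1/20$ for $\All$.
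Let $s$ be the least odd integer with $s\ge\lambda L$.
Take $m$ and $b$ from Theorem~\ref{thm:amp}, and put $\ell=\log m=(1-3\lambda)L-O(1)$.
Choose $\delta>0$ so that, for every prime $q\mid Q$,
\begin{equation}\label{eq:delta}
\delta\le\lambda/2,\qquad 66q\delta^2\le\lambda^2/32,\qquad 66q\delta\le1/4 .
\end{equation}

Let $(X,k)$ be an instance of \kClique{} with $N$ vertices and $N2^k\le n^\delta$.
If $k<\sqrt L$, add $\lceil\sqrt L\rceil-k$ universal vertices to $X$ and raise $k$ accordingly.
This changes $2^{O(k^2)}$ by a factor $n^{O(1)}$.
So we may assume
\[
\sqrt L\le k\le\delta L,\qquad N\le2n^\delta .
\]

We define a number of parts $P$ and a size cutoff $w$ by
\[
P=w=K-s\quad\text{for }\Pi_c,\qquad\qquad
P=\lfloor2\ell\rfloor-3k,\quad w=\lceil2\ell\rceil+k\quad\text{for }\All .
\]
In both cases $a_{P+s}=1$.
Fix disjoint sets $V_1,\ldots,V_P\subseteq[m]$ of size $r=\lfloor m/P\rfloor$, and let $V$ be their union.
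For large $n$ we have
\begin{equation}\label{eq:params}
k\le P\le2L,\qquad w-P\le5k,\qquad N\le r,\qquad P+k\le2\log r .
\end{equation}
The first three are immediate.
For the last, note that $2\log r=2\ell-O(\log L)=(2-6\lambda)L-O(\log L)$.
For $\Pi_c$ we have $P+k\le(2-20\lambda)L+1$, and for $\All$ we have $P+k\le2\ell-2\sqrt L$.

Until the end of Section~\ref{sec:r3}, suppose that $(q,B)$ is a good output of Theorem~\ref{thm:amp}, with exceptional set $\cE$.

\subsection{Step 1: Cliques That Meet Every Part}\label{sec:r1}

For a graph $G$ on $[m]$ and a set $U\subseteq V$, define
\[
Y_U(G)=\sum_T a_{|T|+s},
\]
where $T$ ranges over the cliques of $G$ with $T\subseteq U$ and $|T|\le w$ that meet every part $V_i$.

\begin{lemma}\label{lem:Y}
With $2^P$ calls to $B$, we can compute $Y_U(G)$ modulo $q$ for $G\sim\cG_m$ with error probability at most $2^{-b}+2^{-k\ell}+2^{P-n}$.
\end{lemma}
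\begin{proof}
Suppose that $a_{|T|+s}=0$ for every clique $T$ of $G$ with $|T|>w$.
Then inclusion-exclusion gives
\[
Y_U(G)=\sum_{I\subseteq[P]}(-1)^{P-|I|}\,Z_s\Bigl(G\Bigl[U\cap\bigcup_{i\in I}V_i\Bigr]\Bigr).
\]
For $\Pi_c$ the supposition always holds.
For $\All$ it fails only if $\omega(G)>w$, which has probability at most
\[
m^{w+1}2^{-\binom{w+1}2}=2^{(w+1)(\ell-w/2)}\le2^{-k\ell}.
\]
If $G\notin\cE$, then all $2^P$ calls to $B$ are correct except with probability $2^{P-n}$.
\end{proof}

\subsection{Step 2: Planting the Instance}\label{sec:r2}

Call a pair of vertices \emph{controlled} if it lies inside one part or inside $V_1\cup\cdots\cup V_k$.
A \emph{scaffold} is a choice of edge or non-edge for every other pair of $[m]$.

\begin{lemma}\label{lem:degree}
For every scaffold and every $U$, the function $Y_U$ is a polynomial of degree at most $33k^2$ in the edge indicators of the controlled pairs.
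\end{lemma}
\begin{proof}
Each set $T$ contributes a constant times the product of the indicators of its controlled pairs.
Suppose $T$ meets every part and $|T|\le w$, and write $|T\cap V_i|=1+u_i$.
Then $\sum_iu_i\le5k$ by~\eqref{eq:params}.
So $T$ has at most $6k$ vertices in the first $k$ parts.
The other parts contain $\sum_{i>k}\binom{1+u_i}2\le\binom{5k+1}2$ controlled pairs of $T$.
The total is at most $\binom{6k}2+\binom{5k+1}2\le33k^2$.
\end{proof}

Given a scaffold, we complete it to a graph $G^*$ as follows.
There are no edges inside any part.
For $i\le k$, identify the first $N$ vertices of $V_i$ with the vertices of $X$.
For distinct $i,i'\le k$, join a vertex of $V_i$ to a vertex of $V_{i'}$ exactly when they are copies of adjacent vertices of $X$.

\begin{lemma}\label{lem:planted}
Let the scaffold and $U\subseteq V$ be uniformly random.
If $X$ has no $k$-clique, then $Y_U(G^*)=0$.
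Otherwise $Y_U(G^*)\not\equiv0\pmod q$ with probability at least $4^{-P}$.
\end{lemma}
\begin{proof}
The parts are independent sets of $G^*$, and $a_{P+s}=1$.
So $Y_U(G^*)$ is the number of cliques inside $U$ with exactly one vertex in each part.
Call a clique with one vertex in each part a \emph{transversal clique}.
Its vertices in the first $k$ parts form a $k$-clique of $X$, which proves the first claim.

Now fix $v_1\in V_1,\ldots,v_k\in V_k$ forming a copy of a $k$-clique of $X$.
Let $\Lambda$ be the number of transversal cliques containing $v_1,\ldots,v_k$, and put $P'=P-k$.
All pairs that such an extension needs belong to the scaffold.
Two extensions that agree in exactly $i$ of the last $P'$ parts share $ki+\binom i2$ of these pairs.
Hence
\[
\frac{\E[\Lambda^2]}{\E[\Lambda]^2}
\le\sum_{i=0}^{P'}\binom{P'}{i}r^{-i}\,2^{ki+\binom i2}
\le\Bigl(1+\frac{2^{k+P'/2}}{r}\Bigr)^{P'}\le2^{P},
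\]
because $k+P'/2=(P+k)/2\le\log r$.
By the Cauchy--Schwarz inequality, $\Pr[\Lambda>0]\ge2^{-P}$.

If $\Lambda>0$, then $Y_U(G^*)$ is a nonzero multilinear polynomial of degree $P$ over $\Fq$ in the indicator vector of $U$, since distinct cliques give distinct monomials with coefficient $1$.
Fact~\ref{fact:nonzero} completes the proof.
\end{proof}

\subsection{Step 3: The Reduction}\label{sec:r3}

\begin{proof}[Proof of Theorem~\ref{thm:reduction}]
One \emph{test} proceeds as follows.
Choose a scaffold and a set $U\subseteq V$ uniformly.
Apply Lemma~\ref{lem:decode} with $d=33k^2$ to the vector describing $G^*$ on the controlled pairs.
Each point of the list, together with the scaffold, is a graph with distribution $\cG_m$.
Evaluate $Y_U$ on all these graphs by Lemma~\ref{lem:Y}, and output the sum modulo $q$.

\paragraph*{Correctness.}
By Lemma~\ref{lem:degree}, the test outputs $Y_U(G^*)\bmod q$ unless one of the evaluations is wrong.
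Since $k\le\delta L$ and $\ell\ge L/2$, the conditions~\eqref{eq:delta} give $66qk^2\le\min\{b,k\ell\}/2$.
So the test errs with probability at most
\[
2^{66qk^2}\bigl(2^{-b}+2^{-k\ell}+2^{P-n}\bigr)\le2^{-b/2}+2^{-k\ell/2}+2^{-n/2}=n^{-\omega(1)},
\]
where we used $k\ge\sqrt L$.

Run $n^5$ independent tests, and answer yes if any of them outputs a nonzero value.
As $4^{-P}\ge n^{-4}$, Lemma~\ref{lem:planted} shows that this decides $(X,k)$ with error probability $n^{-\omega(1)}$.

\paragraph*{Removing the assumption that $B$ is good.}
Go through the vertices of $X$, and delete a vertex whenever the decision procedure says that a $k$-clique remains without it.
Accept only if the surviving vertices form a $k$-clique, which we check directly.
This never accepts a no-instance, whatever $B$ does.
If $B$ is good, it accepts a yes-instance with probability $1-o(1)$.
Repeat everything $O(n^{C_1}/\epsilon)$ times, each time fixing the coins of the solver afresh and rerunning the procedure of Theorem~\ref{thm:amp} with advantage $\epsilon/2$.
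A yes-instance is then accepted with probability at least $2/3$.

\paragraph*{Running time.}
One test makes at most $2^{66qk^2}2^P\le2^{66qk^2}n^2$ calls to $B$, and each call takes time $n^{C_1}T(n)$.
The total number of tests is $n^{O(1)}$.
For large $n$, factors depending only on $\epsilon$ and $Q$ are absorbed by one more factor of $n$.
So the exponents depend only on $\Pi$ and the largest prime factor of $Q$.
\end{proof}

\subsection{Proofs of Theorems~\ref{thm:main} and~\ref{thm:equiv}}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The expected number of cliques of $G\sim\cG_n$ is at most
$\sum_{i=0}^n n^i2^{-\binom i2}\le(n+1)2^{(L+1/2)^2/2}$.
Backtracking lists the cliques in polynomial time each, so Markov's inequality gives item~1.

For item~2, apply Theorem~\ref{thm:reduction} with $n=\lceil(N2^k)^{1/\delta}\rceil$.

For item~3, suppose that $T(n)\le n^{\gamma\log n}$.
Let $X$ have $N$ vertices, let $k=\lceil\log N\rceil$, and let $h$ be a constant.
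After adding fewer than $h$ universal vertices and raising $k$ accordingly, we may assume that $h$ divides $k$.
Let $X'$ be the graph whose vertices are the $h$-cliques of $X$, two being adjacent if they are disjoint and their union is a clique.
Then $X$ has a $k$-clique if and only if $X'$ has a $(k/h)$-clique.
For large $N$, Theorem~\ref{thm:reduction} applies to $X'$ with $n=\lceil N^{3h/\delta}\rceil$.
The logarithm of the running time is at most
\[
\Bigl(\frac{C}{h^2}+\frac{9\gamma h^2}{\delta^2}+o(1)\Bigr)\log^2N .
\]
Choose $h$ with $C/h^2\le\gamma_0/3$, and then $\gamma=\gamma_0\delta^2/(27h^2)$.
This contradicts Hypothesis~\ref{hyp}, and $\gamma$ depends only on $\gamma_0$, $C$ and $\delta$.

Finally, let $Q\ge2/\epsilon$ be a power of $2$.
An algorithm that is exactly right with probability $\epsilon$ has advantage $\epsilon/2$ modulo $Q$.
The largest prime factor of $Q$ is $2$ for every $\epsilon$, so $\gamma$ is again independent of $\epsilon$.
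\end{proof}

\begin{remark}\label{rem:kxk}
In the $\kappa\times\kappa$ \textsc{Clique} problem~\cite{LMS18}, the vertices form a $\kappa\times\kappa$ grid, and we seek a clique with one vertex in each row.
Suppose that this needs randomized time $2^{\gamma_1\kappa\log\kappa}$ for some constant $\gamma_1>0$.
Split the rows evenly into $k=\lceil\sqrt{\kappa\log\kappa}\,\rceil$ groups.
Create a vertex for each clique with one vertex in every row of a group, and join compatible choices from different groups.
This gives an equivalent \kClique{} instance with $2^{k+O(\log\kappa)}$ vertices.
Adding $O(\log\kappa)$ universal vertices and some isolated ones turns it into an instance of the problem in Hypothesis~\ref{hyp}, with $\log^2N=(1+o(1))\kappa\log\kappa$.
So that hypothesis holds for every $\gamma_0<\gamma_1$.
\end{remark}

\begin{proof}[Proof of Theorem~\ref{thm:equiv}]
Item~2 trivially implies item~1, so assume item~1.
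Here we use new parameters.
Put $\lambda=\min\{c/2,(1-c)/4\}$, and choose $\delta\le\lambda$ with $2q\delta^2\le\lambda^2/32$.
Let $X$ have $N$ vertices, let $K_0=\lceil c\log N\rceil$, and let $h\ge2$ be a constant.
Put $n=\lceil N^{3h/\delta}\rceil$ and $K=\lceil c\log n\rceil$.
Choose $k\in\{\lceil K_0/h\rceil,\lceil K_0/h\rceil+1\}$ so that $s=K-k$ is odd.
For large $N$ we have $2\le k\le\delta\log n$ and $\lambda\log n\le s\le(1-3\lambda)\log n$.

Write $K_0=h_1+\cdots+h_k$ with $1\le h_i\le h$.
Build a $k$-partite graph $X'$ whose $i$-th part consists of the $h_i$-cliques of $X$.
For $i<i'$, join $S$ in part $i$ to $S'$ in part $i'$ if $\max S<\min S'$ and $S\cup S'$ is a clique.
The $k$-cliques of $X'$ are in bijection with the $K_0$-cliques of $X$.

Apply Theorem~\ref{thm:amp} with $Q=q$ to the circuit of size $n^{\gamma\log n}$ given by item~1, and hard-wire a good output $B$.
Since $m\ge\lfloor n^\lambda\rfloor\ge kN^h$, we can pad $X'$ to $m$ vertices with isolated vertices.
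The function $Z_s$ counts $k$-cliques, so it has degree at most $k^2$ in the edges.
Lemma~\ref{lem:decode} therefore recovers $Z_s(X')\bmod q$ from $4^{qk^2}$ calls to $B$, with error probability at most $4^{qk^2}(2^{-b}+2^{-n})=o(1)$.
Take a majority of $O(N^2)$ runs, and fix coins that work for all $X$.
The logarithm of the size of the resulting circuit is $O(q/h^2+\gamma h^2/\delta^2+o(1))\log^2N$.
The coefficient can be made arbitrarily small by choosing first $h$ and then $\gamma$.
\end{proof}

\section{Random Induced Subgraphs as Samplers}\label{sec:sampler}

Let $f$ be a real function on graphs with vertex set $[m]$.
We expand it in the Fourier basis of the cube $\bits^{\binom m2}$.
The coefficients $\hat f(F)$ are indexed by edge sets $F$, and $v(F)$ denotes the number of vertices that $F$ touches.
Define
\[
\Stab_\rho(f)=\sum_F\rho^{v(F)}\hat f(F)^2 .
\]
Conditioning on $G[W]$ retains exactly the Fourier terms with all edges inside $W$.
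So, for a $\rho$-random subset $W\subseteq[m]$,
\begin{equation}\label{eq:stab}
\Stab_\rho(f)=\E_W\E_{G\sim\cG_m}\Bigl[\E\bigl[f(G)\bigm| G[W]\bigr]^2\Bigr].
\end{equation}

The Bonami--Beckner inequality~\cite[Chapter~9]{OD14} states that $\sum_F\theta^{|F|}\hat f(F)^2\le\|f\|_{1+\theta}^2$ for $0<\theta\le1$.
If $f$ takes values in $[0,1]$ and has mean at most $\mu$, it follows that for every $d\ge0$,
\begin{equation}\label{eq:level}
\sum_{|F|\le d}\hat f(F)^2\le\theta^{-d}\mu^{2/(1+\theta)} .
\end{equation}

\begin{lemma}\label{lem:stab}
Let $f$ take values in $[0,1]$, and let $0<\rho\le1$.
\begin{enumerate}
\item If $\E f\le\mu$, then $\Stab_\rho(f)\le\mu\bigl(\rho^J+3^{J^2}\sqrt\mu\bigr)$ for every integer $J\ge1$.
\item If $\E f=\mu\ge2^{-b}$ and $\rho\le2^{-3\sqrt b-1}$, then $\Stab_\rho(f)\le\frac32\mu^2$.
\end{enumerate}
\end{lemma}
\begin{proof}
For item~1, the terms with $v(F)\ge J$ contribute at most $\rho^J\E[f^2]\le\rho^J\mu$.
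The other terms have $|F|\le J^2$, and we apply~\eqref{eq:level} with $\theta=1/3$.

For item~2, let $W_i=\sum_{v(F)=i}\hat f(F)^2$.
Then $W_0=\mu^2$ and $W_1=0$.
We claim that $W_i\le\mu^22^{3i\sqrt b}$ for all $i\ge2$.
If $i>\sqrt b$, then $W_i\le\mu\le\mu^22^b\le\mu^22^{i\sqrt b}$.
If $i\le\sqrt b$, apply~\eqref{eq:level} with $d=i^2/2$ and $\theta=i/\sqrt b$.
Using $2/(1+\theta)\ge2-2\theta$ and $\log x\le x$, we get
\[
\log\frac{W_i}{\mu^2}\le\frac{i^2}2\log\frac{\sqrt b}{i}+2\theta b\le\frac{i\sqrt b}2+2i\sqrt b .
\]
This proves the claim, and so $\Stab_\rho(f)\le\mu^2(1+\sum_{i\ge2}2^{-i})=\frac32\mu^2$.
\end{proof}

Let $n'\ge gm$, and identify $gm$ of the vertices of $[n']$ with $[m]\times[g]$.
For a graph $H$ on $[n']$ and $y\in[g]^m$, let $H_y$ be the graph on $[m]$ induced by the vertices $(i,y_i)$.
A \emph{random extension} of a graph $G$ on $[m]$ is obtained by choosing $y$ uniformly and then choosing $H$ uniformly subject to $H_y=G$.

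\begin{lemma}[Sampler Lemma]\label{lem:sampler}
Let $g\ge2^{3\sqrt b+1}$ and $\cG_{n'}(\cB)\le1/16$.
Let $\cE$ be the set of graphs on $[m]$ whose random extension lies in $\cB$ with probability greater than $1/3$.
Then $\cG_m(\cE)<2^{-b}$.
\end{lemma}
\begin{proof}
Suppose that $\mu=\cG_m(\cE)\ge2^{-b}$.
Put $f=\one_{\cE}$ and $\Phi(H)=\E_yf(H_y)$.
Let $H\sim\cG_{n'}$, and let $y,y'$ be independent and uniform.
The set $W=\{i:y_i=y'_i\}$ is a $(1/g)$-random subset of $[m]$.
Given $y$ and $y'$, the graphs $H_y$ and $H_{y'}$ agree on $W$ and are otherwise independent.
By~\eqref{eq:stab} and Lemma~\ref{lem:stab}, $\E[\Phi^2]=\Stab_{1/g}(f)\le\frac32\mu^2$.
The definition of $\cE$ and the Cauchy--Schwarz inequality now give
\[
\frac\mu3<\E[\one_{\cB}\Phi]\le\frac14\sqrt{\frac32}\,\mu<\frac\mu3,
\]
a contradiction.
\end{proof}

\section{Direct Product Theorem}\label{sec:dp}

We need a direct product theorem that tolerates a few wrong coordinates.
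It matters that the tolerated fraction $\beta/24$ does not depend on $\alpha$, and that the success probability $\alpha'$ does not depend on $t$.

\begin{lemma}\label{lem:dp}
For every $Q\ge2$ and $\alpha,\beta\in(0,1)$, there are $t_0=t_0(Q,\alpha,\beta)$ and $\alpha'=\alpha'(Q,\alpha,\beta)>0$ with the following property.
Let $f$ map a finite set to $\Fq$ with $q\le Q$, let $\nu$ be a distribution on that set, and let $t\ge t_0$.
Let $\mathcal C$ be a randomized algorithm that, on input $(x_1,\ldots,x_t)\sim\nu^t$, outputs with probability at least $\alpha$ a vector differing from $(f(x_1),\ldots,f(x_t))$ in at most $\beta t/24$ coordinates.

Then a randomized procedure outputs, with probability at least $\alpha'$, a randomized algorithm $\mathcal D$ with $\Pr_{x\sim\nu,\mathcal D}[\mathcal D(x)\ne f(x)]\le\beta$.
Both the procedure and $\mathcal D$ use only a number of calls to $\mathcal C$, samples from $\nu$ and other operations that is bounded in terms of $Q,\alpha,\beta,t$.
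\end{lemma}
\begin{proof}
Put $\gamma=\beta/24$.
By permuting the inputs at random, we may assume that $\mathcal C$ treats all coordinates symmetrically.
Let $S_r$ be the event that its first $r$ outputs are correct, and let $p_r=\Pr[S_r]$, so that $p_0=1$.
Choose $r_0$ with
\[
(1-3\gamma)^{r_0}<\sigma:=\alpha(1-2\gamma)^{r_0}.
\]
Given their number, the wrong coordinates form a uniformly random set.
So $p_{r_0}\ge\sigma$ whenever $t\ge2r_0$.
Consequently some $r<r_0$ satisfies $p_{r+1}\ge(1-3\gamma)p_r$, and also $p_r\ge\sigma$.

For $w=(x_1,\ldots,x_r)$, put $u(w)=\Pr[S_r\mid w]$ and $e(w)=\Pr[S_r\setminus S_{r+1}\mid w]$.
Call $w$ \emph{useful} if $u(w)\ge\sigma/4$ and $e(w)\le6\gamma u(w)$.
Since $\E e\le3\gamma p_r$, the other tuples contribute at most $\sigma/4+p_r/2\le3p_r/4$ to $\E u=p_r$.
Hence $w$ is useful with probability at least $\sigma/4$.

The procedure guesses $r$, samples $w$, and guesses the values $f(x_1),\ldots,f(x_r)$.
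With probability at least $\alpha'=\sigma/(4r_0Q^{r_0})$, both guesses are right and $w$ is useful.
Assume this from now on.
On input $x$, the algorithm $\mathcal D$ makes $\lceil(8/\sigma)\ln(4/\beta)\rceil$ trials.
Each trial runs $\mathcal C$ on $w$, then $x$, then $t-r-1$ fresh samples.
At the first trial in which the first $r$ outputs equal the guessed values, $\mathcal D$ returns output number $r+1$.

Let $u(w,x)$ and $e(w,x)$ be the probabilities above, conditioned also on $x_{r+1}=x$.
Given $w$, the variables $u(w,x_i)-u(w)$ for $i>r$ are the projections of $\one_{S_r}$ onto pairwise orthogonal subspaces.
By Bessel's inequality, $\mathrm{Var}_x\,u(w,x)\le1/(t-r)\le2/t$.
By Chebyshev's inequality,
\[
\Pr_x[u(w,x)<u(w)/2]\le\frac{128}{t\sigma^2}\le\frac\beta4
\]
once $t_0$ is large enough.
For any other $x$, each trial is accepted with probability at least $\sigma/8$, so all trials are rejected with probability at most $\beta/4$.
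The first accepted trial is wrong with probability $e(w,x)/u(w,x)\le2e(w,x)/u(w)$.
The mean of this bound over $x$ is at most $12\gamma=\beta/2$.
The three contributions sum to $\beta$.
\end{proof}

\section{Hardness Self-Amplification}\label{sec:amp}

This section proves Theorem~\ref{thm:amp}.
All statements hold uniformly over the sequence $a$.
The \emph{error} of a deterministic algorithm at size $n$ is the fraction of $n$-vertex graphs on which it is wrong.

\subsection{The Switch Gadget}

Fix constants $j,t\ge1$, and put $n'=n-2jt$.
The gadget has $t$ groups of $2j$ vertices, with no edges between different groups.
Each group contains $j$ designated disjoint pairs, called \emph{switches}.
All other pairs inside a group are edges.
A \emph{state} $x=(x_1,\ldots,x_t)\in(\bits^j)^t$ specifies which switches are edges.

An \emph{environment} $\xi$ consists of a graph $R$ on $[n']$, a bipartite graph between the gadget and $[n']$, and a labeling of all $n$ vertices by $[n]$.
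These three are chosen uniformly and independently.
Let $H_\xi(x)$ be the resulting labeled graph when the gadget is in state $x$.
Let $U_i\subseteq[n']$ be the set of vertices adjacent to all of group $i$.
The sets $U_1,\ldots,U_t$ are independent $4^{-j}$-random subsets, and they are independent of $R$.

It is easy to sample $\xi$ given $R$ and any of the sets $U_i$.
A vertex in $U_i$ is joined to the whole group, and any other vertex is joined to a uniformly random proper subset of it.

The \emph{top coefficient} of a function $h$ on $\bits^j$ is $\sum_y(-1)^{j-|y|}h(y)$.
It is the coefficient of $y_1\cdots y_j$ in the multilinear expansion of $h$.

\begin{lemma}\label{lem:gadget}
\leavevmode
\begin{enumerate}
\item For every $\xi$ and $s$ there are integer functions $h_1,\ldots,h_t$ on $\bits^j$ such that
\[
Z_s(H_\xi(x))=Z_s(R)+\sum_{i=1}^th_i(x_i)\qquad\text{for all }x,
\]
and the top coefficient of $h_i$ is $Z_{s+2j}(R[U_i])$.
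\item For all large $n$, every state $x$ and every set $\cB$ of $n$-vertex graphs,
\[
\bigl|\Pr_\xi[H_\xi(x)\in\cB]-\cG_n(\cB)\bigr|\le n^{-1/4}\,\cG_n(\cB)+2^{-n}.
\]
\end{enumerate}
\end{lemma}
\begin{proof}
A clique that meets the gadget meets exactly one group, say group $i$, in a set $S$.
The indicator that $S$ is a clique is the product of the switches contained in $S$.
The product of all $j$ switches arises only when $S$ is the whole group.
In that case the rest of the clique is an arbitrary clique of $R[U_i]$.
This proves item~1.

For item~2, let $Y(H)$ be the density of the law of $H_\xi(x)$ with respect to $\cG_n$.
It equals $2^{\binom{2jt}2}$ times the fraction of injections from the gadget into $[n]$ that are induced embeddings of the gadget in state $x$.
Thus $\E Y=1$ and $Y=O(1)$, and changing one pair of $H$ changes $Y$ by $O(n^{-2})$.
McDiarmid's bounded differences inequality gives $\Pr[|Y-1|>n^{-1/4}]\le2\exp(-\Omega(n^{3/2}))$, and item~2 follows.
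\end{proof}

\subsection{Step 1: From a Small Advantage to a Small Constant Error}

\begin{lemma}\label{lem:step1}
For every $Q\ge2$ and $\epsilon,\beta\in(0,1)$, there are constants $j\ge1$ and $\alpha>0$ and a randomized procedure such that the following holds for all large $n$.
Let the oracle $A$ compute $Z_0$ modulo $Q$ with advantage $\epsilon$ at size $n$.
With probability at least $\alpha$, the procedure outputs
\begin{itemize}
\item a prime $q\mid Q$ and a size $n_0$ with $4^{-j}n/2\le n_0\le n$, and
\item a deterministic algorithm that makes $O(1)$ calls to $A$ and computes $Z_{2j}\bmod q$ with error at most $\beta$ at size $n_0$.
\end{itemize}
The procedure and the algorithm run in time $O(n^{C_0})$ for an absolute constant $C_0$.
\end{lemma}
\begin{proof}
Summing over the additive characters $\chi$ of $\ZQ$, we have
\[
\Pr_{H\sim\cG_n}[A(H)\equiv Z_0(H)\pmod Q]=\frac1Q\sum_\chi\E_H\chi\bigl(A(H)-Z_0(H)\bigr).
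\]
So some nontrivial $\chi$ satisfies $|\E_H\chi(A(H)-Z_0(H))|\ge\epsilon$.
The procedure guesses $\chi$, which costs a factor $Q$ in the success probability.
It lets $q$ be the least prime factor of the order of $\chi$.

\paragraph*{Constants.}
With $t_0$ and $\alpha'$ from Lemma~\ref{lem:dp}, put
\[
\beta_2=\frac\beta4,\qquad\beta_1=\frac{\beta_2}{72},\qquad\epsilon_1=\frac{\epsilon^3}{24},\qquad
\alpha_1=\alpha'\Bigl(Q,\frac{\epsilon_1}2,\beta_1\Bigr),\qquad\alpha_2=\frac{\epsilon_1\alpha_1}4 .
\]
Choose $j\ge1$ so that $t'=4^j/2$ is at least $t_0(Q,\alpha_2,\beta_2)$.

Consider a function $h:\bits^j\to\ZQ$ whose top coefficient is not divisible by $q$.
Then $\chi\circ h$ is not constant.
Otherwise all differences of values of $h$ would be divisible by $q$, and the top coefficient is a sum of such differences.
There are finitely many choices of $h$ and $\chi$, so $|\E_y\chi(h(y))|\le\kappa$ for a constant $\kappa=\kappa(j,Q)<1$.
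Choose an integer $D\ge1$ with $\kappa^D\le\epsilon^2/8$.
Finally, choose $t\ge\max\{t_0(Q,\epsilon_1/2,\beta_1),\,24D/\beta_1\}$.
We use the gadget with parameters $j$ and $t$.

\paragraph*{List decoding the switches.}
Given $\xi$, query $A$ on all $2^{jt}$ graphs $H_\xi(x)$.
Consider functions of the form $\psi(x)=\sum_i\psi_i(x_i)$ with $\psi_i:\bits^j\to\ZQ$.
The \emph{signature} of $\psi$ is the vector in $\Fq^t$ of the top coefficients of $\psi_1,\ldots,\psi_t$ modulo $q$.
Call $\psi$ a \emph{candidate} if
\[
\bigl|\E_x\chi\bigl(A(H_\xi(x))-\psi(x)\bigr)\bigr|\ge\epsilon/2 .
\]
Take a maximal family of candidates whose signatures are pairwise at Hamming distance at least $D$, and output the signature of a random member.
This is a computation of constant size.

Let the family have $u\ge1$ members.
The blocks $x_i$ are independent, so distinct members $\psi,\psi'$ satisfy $|\E_x\chi(\psi(x)-\psi'(x))|\le\kappa^D\le\epsilon^2/8$.
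Multiply each function $\chi\circ\psi$ by a unit complex number that makes its inner product with $x\mapsto\chi(A(H_\xi(x)))$ real and positive, and add these functions.
The Cauchy--Schwarz inequality gives $(u\epsilon/2)^2\le u+u^2\epsilon^2/8$.
Thus $u\le8/\epsilon^2$.

By Lemma~\ref{lem:gadget}(1), the function $x\mapsto Z_0(H_\xi(x))\bmod Q$ has the required form, with the constant $Z_0(R)$ absorbed into one summand.
Its signature is $(Z_{2j}(R[U_i])\bmod q)_{i\le t}$.
By Lemma~\ref{lem:gadget}(2), its correlation with $A$, averaged over $\xi$, is at least $\epsilon-o(1)$ in absolute value.
So it is a candidate with probability at least $\epsilon/2-o(1)\ge\epsilon/3$.
In that case, by maximality, its signature is within distance $D$ of the signature of some member of the family.
Altogether, with probability at least $\epsilon_1$, our output agrees with $(Z_{2j}(R[U_i])\bmod q)_{i\le t}$ in all but $D\le\beta_1t/24$ coordinates.

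\paragraph*{First direct product: subsets of a fixed graph.}
Fix $R$.
Let $\mathcal C_R$ be the algorithm that takes $U_1,\ldots,U_t$, samples the rest of $\xi$, and runs the list decoder.
For at least an $\epsilon_1/2$ fraction of the graphs $R$, it succeeds with probability at least $\epsilon_1/2$.
Apply Lemma~\ref{lem:dp} to $\mathcal C_R$ and the function $U\mapsto Z_{2j}(R[U])\bmod q$, and let $\mathcal D_R$ be the algorithm produced.
Call $(R,\mathcal D_R)$ \emph{accurate} if $\mathcal D_R$ errs with probability at most $\beta_1$ on a $4^{-j}$-random subset $U$.
For $R\sim\cG_{n'}$, the pair is accurate with probability at least $\epsilon_1\alpha_1/2$.

\paragraph*{Second direct product: independent graphs.}
Let $\nu$ be the law of a graph obtained by drawing $m\sim\Bin(n',4^{-j})$ and then $G\sim\cG_m$.
We define an algorithm $\mathcal C$ on inputs $(G_1,\ldots,G_{t'})\sim\nu^{t'}$.
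The total number of vertices has mean $n'/2$ and exceeds $n'$ with probability $o(1)$, in which case $\mathcal C$ gives up.
Otherwise it chooses uniformly random disjoint sets $U'_1,\ldots,U'_{t'}\subseteq[n']$ of the right sizes.
It builds $R$ with $R[U'_i]=G_i$ for all $i$ and with all other pairs uniformly random.
It then generates $\mathcal D_R$ and outputs $(\mathcal D_R(U'_i))_{i\le t'}$.

Condition on $\mathcal C$ not giving up.
Then $R$ is uniform, and $(R,\mathcal D_R)$ is independent of the sets $U'_i$.
Each $U'_i$ is within total variation distance $o(1)$ of a $4^{-j}$-random subset.
So, if the pair is accurate, the expected fraction of wrong outputs is at most $\beta_1+o(1)$.
By Markov's inequality, this fraction is at most $3\beta_1=\beta_2/24$ with probability at least $2/3-o(1)$.
Hence $\mathcal C$ satisfies the hypothesis of Lemma~\ref{lem:dp} with parameters $\alpha_2$ and $\beta_2$.

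With constant probability we thus obtain a randomized algorithm that computes $Z_{2j}\bmod q$ with error probability at most $\beta_2$ under $\nu$.
Draw $n_0\sim\Bin(n',4^{-j})$, and fix the coins of this algorithm at random.
With probability at least $3/4-o(1)$, the error at size $n_0$ is at most $4\beta_2=\beta$ and $n_0\ge4^{-j}n/2$.
All the algorithms involved build only a constant number of graphs on at most $n$ vertices, which gives the stated costs.
\end{proof}

\subsection{Step 2: Dividing the Error by an Arbitrary Constant}

\begin{lemma}\label{lem:step2}
For every $M\ge1$, there are constants $t\ge2$ and $\beta_0\in(0,1)$ and a randomized polynomial-time procedure such that the following holds for all large $n$.
Let $q$ be a prime, $s\ge0$, and $2^{-n}\le\beta\le\beta_0$.
Let the oracle $A$ compute $Z_s\bmod q$ with error at most $\beta$ at size $n$.
With probability at least $1/2$, the procedure outputs
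\begin{itemize}
\item a size $m$ with $|m-n/4|\le n^{2/3}$, and
\item a deterministic polynomial-time algorithm that makes $3\cdot2^t$ calls to $A$ and computes $Z_{s+2}\bmod q$ with error at most $\beta/M$ at size $m$.
\end{itemize}
\end{lemma}
\begin{proof}
Use the gadget with $j=1$, so that a state is a vector $x\in\bits^t$.
Let $\cB$ be the set of environments $\xi$ for which $A$ errs on $H_\xi(x)$ for at least a quarter of the states.
By Lemma~\ref{lem:gadget}(2), $A$ errs on $H_\xi(x)$ with probability at most $3\beta$ for each $x$.
So $\Pr[\xi\in\cB]\le\mu:=12\beta$.

By Lemma~\ref{lem:gadget}(1), turning on switch $i$ increases $Z_s(H_\xi(x))$ by $Z_{s+2}(R[U_i])$.
The states split into $2^{t-1}$ pairs that differ only in switch $i$.
If $\xi\notin\cB$, fewer than half of these pairs contain an error.
A majority vote over the pairs then recovers $Z_{s+2}(R[U_i])\bmod q$.

\paragraph*{The algorithm.}
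On input $G$, one trial chooses $i\in[t]$ uniformly, samples $\xi$ conditioned on $R[U_i]=G$, and outputs this majority vote.
The trial fails with probability at most
\[
p(G):=\frac1t\sum_{i=1}^t\Pr\bigl[\xi\in\cB\bigm| R[U_i]=G\bigr].
\]
The algorithm takes the majority of three trials, so it fails with probability at most $3p(G)^2$.

\paragraph*{Bounding the failure probability.}
Let $\nu$ be the common law of the graphs $R[U_i]$, namely $\cG_m$ with $m\sim\Bin(n',1/4)$.
Then $\E_\nu p\le\mu$.
Call a size $m$ \emph{light} if $\E_{\cG_m}p\le4\mu$.
The random size is light with probability at least $3/4$.
Let $f$ equal $p$ on graphs of light size and $0$ on other graphs, and let $f_m$ be its restriction to size $m$.
Put $\Phi(\xi)=\frac1t\sum_if(R[U_i])$.
Then
\begin{equation}\label{eq:cs}
\E_\nu[f^2]=\E_\nu[fp]=\E_\xi[\one_{\cB}\Phi]\le\sqrt{\mu\,\E[\Phi^2]} .
\end{equation}

The diagonal terms of $\E[\Phi^2]$ contribute at most $\mu/t$.
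For an off-diagonal term, fix $U_1$ and $U_2$, and put $W=U_1\cap U_2$.
Given $R[W]$, the graphs $R[U_1]$ and $R[U_2]$ are independent.
Writing $\varphi_i=\E[f(R[U_i])\mid U_1,U_2,R[W]]$, we get
\[
\E\bigl[f(R[U_1])f(R[U_2])\bigr]=\E[\varphi_1\varphi_2]\le\tfrac12\E[\varphi_1^2+\varphi_2^2]=\E[\varphi_1^2].
\]
Given $U_1$, the set $W$ is a $(1/4)$-random subset of $U_1$.
By~\eqref{eq:stab} and Lemma~\ref{lem:stab}(1), for every $J\ge1$,
\[
\E[\varphi_1^2]=\E_m\Stab_{1/4}(f_m)\le4\mu\bigl(4^{-J}+3^{J^2}\sqrt{4\mu}\bigr).
\]
Substituting into~\eqref{eq:cs} gives
\[
\E_\nu[f^2]\le\mu\tau,\qquad\text{where }\ \tau^2=\frac1t+4^{1-J}+8\cdot3^{J^2}\sqrt\mu .
\]
Choose $t$ and $J$ large, and then $\beta_0$ small, so that $\tau\le1/(288M)$.

\paragraph*{Fixing the size and the coins.}
The procedure draws $m\sim\Bin(n',1/4)$ and fixes the coins of the algorithm at random.
The product of the resulting error and the indicator that $m$ is light has mean at most $3\mu\tau\le\beta/(8M)$.
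So, with probability at least $3/4-1/8$, the size is light and the error is at most $\beta/M$.
Finally, $|m-n/4|\le n^{2/3}$ holds with probability $1-o(1)$.
\end{proof}

\subsection{Step 3: Reaching Quasi-Polynomially Small Error}

\begin{proof}[Proof of Theorem~\ref{thm:amp}]
Write $L=\log n$, and let $\bar q$ be the largest prime factor of $Q$.
Take $t$ and $\beta_0$ from Lemma~\ref{lem:step2} with $M=2^{\lceil21\bar q/\lambda\rceil}$.
Apply Lemma~\ref{lem:step1} with $\beta=\beta_0$ to obtain $j$, $q$ and $n_0$.
Then apply Lemma~\ref{lem:step2} repeatedly,
\[
r=\frac{s-1}2-j
\]
times in all, each time with the previous algorithm as the oracle.
For large $n$ we have $\lambda L/3\le r\le L/2$.
If a size ever falls outside its stated range, the procedure stops with an arbitrary output.

\paragraph*{The outcome of the iteration.}
Let $n_i$ be the size after $i$ rounds.
Then $n_{i+1}\ge(n_i/4)(1-4n_i^{-1/3})$.
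By induction, every $n_i$ satisfies
\[
n_i\ge4^{-j-i}n/4\ge2^{-s}n/2\ge n^{3\lambda}/2,
\]
because the factors $1-4n_i^{-1/3}$ have product $1-o(1)$.
The error bound after $i$ rounds is $\beta_0M^{-i}\ge n^{-O(1)}\ge2^{-n_i}$, so Lemma~\ref{lem:step2} applies in every round.

With probability at least $\alpha2^{-r}\ge\alpha/\sqrt n$, all rounds succeed.
We then have a deterministic algorithm $A'$ that computes $Z_{s-1}\bmod q$ at size $n_r$ with error at most
$M^{-r}\le n^{-7q}$.
Its running time is $(3\cdot2^t)^rn^{O(1)}$, a polynomial whose degree depends only on $\lambda$ and $\bar q$.
Assume from now on that all rounds succeed.

\paragraph*{All induced subgraphs of a typical graph.}
For a graph $H$ on $[n_r-1]$ and a set $S\subseteq[n_r-1]$, let $H^S$ be obtained by adding the vertex $n_r$ with neighborhood $S$.
Then
\[
\Psi_H(S):=Z_{s-1}(H^S)=Z_{s-1}(H)+Z_s(H[S]).
\]
This is a polynomial of degree at most $\omega(H)$ in the indicator vector of $S$.

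Put $d=\lceil3L\rceil$.
Let $\cB$ be the set of graphs $H$ such that $\omega(H)>d$, or such that $A'$ errs on $H^S$ for more than a $4^{-qd}/20$ fraction of the sets $S$.
If $H$ and $S$ are uniform, then so is $H^S$.
Hence
\[
\cG_{n_r-1}(\cB)\le n^{d+1}2^{-\binom{d+1}2}+20\cdot4^{qd}n^{-7q}=o(1).
\]
Let $H\notin\cB$, and let $S$ be arbitrary.
Lemma~\ref{lem:decode} recovers both $\Psi_H(S)$ and $\Psi_H(\emptyset)$ modulo $q$ from $2\cdot4^{qd}=O(n^{6q})$ calls to $A'$, with probability at least $9/10$.
This gives
\[
Z_s(H[S])=\Psi_H(S)-\Psi_H(\emptyset)+a_s .
\]

\paragraph*{The algorithm $B$.}
Put $g=\lceil n^\lambda\rceil$.
For large $n$ we have $gm\le n_r-1$ and $g\ge2n^{3\lambda/4}=2^{3\sqrt b+1}$.
On input $(G,U)$, one trial draws a random extension $(y,H)$ of $G$ to $n_r-1$ vertices.
It then computes $Z_s(H[S])\bmod q$ as above for $S=\{(i,y_i):i\in U\}$.
The graph $H[S]$ is isomorphic to $G[U]$.

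Let $\cE$ be the set given by Lemma~\ref{lem:sampler} for $\cB$, so that $\cG_m(\cE)<2^{-b}$.
For every $G\notin\cE$ and every $U$, a trial is correct with probability at least $\frac23\cdot\frac9{10}=\frac35$.
The algorithm $B$ outputs the majority of $O(n)$ trials, which is correct with probability at least $1-2^{-n}$.
All running times are polynomials whose degree depends only on $\lambda$ and $\bar q$, so a suitable constant $C_1$ exists.
\end{proof}

\end{document}
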